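# The least Morse index of a 2k-ended solution of the Allen–Cahn equation is 2k − 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every entire planar solution of $\Delta u=W'(u)$ with $2k$ ends has Morse index at least $2k-3$, for every double-well potential $W$. For the classical Allen–Cahn equation we show that this bound is attained for every $k\ge2$. The extremal solutions are new. For $k\ge5$ they can be chosen so that their blow-down is not a union of lines.

## 1. Introduction

Let $W$ be smooth, with $W>0$ on $(-1,1)$, $W(\pm1)=W'(\pm1)=0$ and $W''(\pm1)>0$. We study solutions $u:\mathbb R^2\to(-1,1)$ of
$$\Delta u=W'(u).$$
The Morse index $\operatorname{ind}(u)$ is the index of $Q(\psi)=\int|\nabla\psi|^2+W''(u)\psi^2$ on $C_c^\infty(\mathbb R^2)$. A *Jacobi field* is a solution of $L\psi:=-\Delta\psi+W''(u)\psi=0$.

Let $H$ be the increasing one-dimensional solution with $H(0)=0$. We say that $u$ has $2k$ *ends* if there are distinct unit vectors $e_1,\dots,e_{2k}$, in cyclic order, and numbers $r_l$ such that
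$$u(z)=H\big((-1)^l(z\cdot e_l^\perp-r_l)\big)+O(e^{-c|z|})$$
in the sector of directions nearest to $e_l$. For the classical potential, a nonconstant solution has finite index if and only if it has this form [Wa, WW, KLP].

A single transition layer follows a geodesic, as in the two-end solutions of Agudelo and Zúñiga [AZ] for an inhomogeneous equation. Multiple-end solutions are the models for points where layers meet. They were constructed in [DFP, DKPW, KLPW]. The following was known about their index.

- Mantoulidis [Ma] proved $\operatorname{ind}(u)\ge k-1$ and expected this to be sharp. It is still the planar bound quoted in [LWWW].
- For the integrable sine-Gordon potential, Liu and Wei [LW] classified all $2k$-ended solutions. They have index $k(k-1)/2$, and their ends come in opposite pairs. Chodosh and Mantoulidis [CM] used this pairing to show that the $p$-widths of a surface are attained by closed geodesics.
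- For other potentials, the value of the index is listed as an open problem in [LW].

**Theorem A.** For every $W$ as above, a solution with $2k\ge4$ ends has $\operatorname{ind}(u)\ge2k-3$.

**Theorem B.** Let $W=\frac12(1-u^2)^2$, which gives the classical Allen–Cahn equation after a dilation. There is $\beta_*>0$ with the following property. Let $k\ge3$, $N=k-2$, and let $-\beta_*<\beta_1<\dots<\beta_N<\beta_*$ have sum zero. For all small $\alpha>0$ there is a $2k$-ended solution of index exactly $2k-3$ whose ends have the directions
$$\frac{(\pm\alpha,\pm1)}{\sqrt{1+\alpha^2}},\qquad(\pm\cos\theta_j,\sin\theta_j),\quad\text{where }\sin\theta_j=\beta_j\alpha^{1+\sqrt3}.$$

The saddle solution has four ends and index one [Sc]. So, for the classical equation:

1. The least index of a $2k$-ended solution is exactly $2k-3$ for every $k\ge2$. In particular, the bound $k-1$ is not attained for any $k\ge3$.
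2. The sine-Gordon formula $k(k-1)/2$ fails for every $k\ge4$, even in order of growth.
3. For $k\ge5$ the ends need not come in opposite pairs: choose the set $\{\beta_j\}$ not symmetric about $0$.

Theorem A strengthens the nodal domain argument of [Ma]. Using Modica's inequality, we show that a nodal domain of $u_y$ yields further unstable directions when it contains several ends.

The solutions in Theorem B look like ladders. Two nearly vertical *rails* obey the Toda equation, as in [DKPW], and are crossed by $N$ nearly horizontal *rungs*. The two crossings on a rung interact through the internal mode of $H$, which sine-Gordon lacks. This bends the rungs away from each other.

## 2. Proof of Theorem A

Write $z=(x,y)$, $\nabla^\perp=(-\partial_y,\partial_x)$ and $P=W(u)-\frac12|\nabla u|^2$. By [Mo], $P\ge0$. By [CGS], equality at one point forces $u$ to be one-dimensional. Hence $P>0$. Both $P$ and $\nabla P$ decay exponentially.

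Rotate so that no $e_l$ is vertical, and put $v=u_y$. Far out in a half-strip around the $l$-th end, $|v|\ge c>0$, and $v$ has the sign of $(-1)^le_l\cdot(1,0)$. The first component of $e_l$ changes sign at most twice around the cycle. We can therefore *mark* $2k-2$ ends on which the signs of $v$ alternate.

The equation gives
$$u_x\nabla v-v\nabla u_x=\nabla^\perp P.\tag{1}$$
Since $Lu_x=Lv=0$, integration by parts gives the second inner variation formula
$$Q(au_x+bv)=\int|u_x\nabla a+v\nabla b|^2+2P\,\nabla^\perp a\cdot\nabla b\tag{2}$$
for compactly supported $a,b$.

Call a pair $(a,b)$ *admissible* if:

- $a$ is smooth, and $a,\nabla a$ are bounded;
- $\operatorname{supp}\nabla a\subset\{v\ne0\}$, and outside a compact set it lies in half-strips along the ends;
- $b$ is bounded and smooth on $\{v\neq0\}$, and $u_x\nabla a+v\nabla b\in L^2(\{v\ne0\})$.

Let $\mathcal Q(a,b)$ be the right side of (2), integrated over $\{v\neq0\}$.

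We use logarithmic cutoffs $\chi_R\to1$ with $\int|\nabla\chi_R|^2\to0$. We also use $\eta_\delta=\eta(|v|/\delta)$, where $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. Note that $v\nabla\eta_\delta\to0$ in $L^2_{\rm loc}$. For admissible pairs,
$$\lim_{R\to\infty}\lim_{\delta\to0}Q\big(\chi_R(au_x+\eta_\delta bv)\big)=\mathcal Q(a,b).\tag{3}$$
For the first term of (2) this is immediate. For the second, write it as $-2\int\chi_R\eta_\delta b\,\nabla P\cdot\nabla^\perp(\chi_Ra)$ before taking limits.

**Lemma 1.** Suppose $v$ has at least $F$ nodal domains and $\mathcal Q$ is negative definite on an $n$-dimensional space of admissible pairs. Then $\operatorname{ind}(u)\ge n+F-1$. With $n=0$, this holds for any bounded Jacobi field in place of $v$.

*Proof.* Take $F-1$ of the nodal domains $\Omega$. The pairs $(0,1_\Omega)$ lie in the radical of $\mathcal Q$. The distributions $L(v1_\Omega)$ are linearly independent by unique continuation, so they have a dual family in $C_c^\infty$.

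Consider the Gram matrix of $Q$ on the approximations (3) of the $n$ negative directions, on those of the functions $v1_\Omega$, and on the dual family. It converges to
$$\begin{pmatrix}M&0&*\\0&0&I\\ *&I&*\end{pmatrix},\qquad M<0.$$
This matrix has $n+F-1$ negative eigenvalues. When $n=0$ we have used only $Q(bv)=\int v^2|\nabla b|^2$, which holds for every Jacobi field. ∎

**Lemma 2.** Let a nodal domain $\Omega$ of $v$ contain $m\ge2$ marked ends, and let $\mathbb R^2\setminus\Omega$ have $h$ bounded components. Then $\mathcal Q$ is negative definite on a space of dimension at least $m-1-h$ of admissible pairs with $\operatorname{supp}\nabla a\subset\Omega$ and $b=0$ outside $\Omega$.

*Proof.* **The functions $a$.** For $l=2,\dots,m$, join the first of these ends to the $l$-th by a properly embedded curve in $\Omega$ that is straight outside a compact set. Let $a_l$ be the indicator function of one side of this curve, smoothed inside $\Omega$ so that far out it depends only on the normal variable. For $\mathbf c\in\mathbb R^{m-1}$ put $a=\sum c_la_l$.

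Along each end, $\zeta=u_x/v$ converges exponentially to a constant $\zeta_\infty$. Let $b^0=-\zeta_\infty a$ far out in a thin sector around each end, cut off smoothly in angle and radius. Then $u_x\nabla a+v\nabla b^0$ decays exponentially.

Put $\varrho=P^2/v^2$ and
$$\Theta(\beta)=u_x\nabla a+v\beta+(P/v)\nabla^\perp a.$$
Completing the square gives
$$\mathcal Q(a,b1_\Omega)=\int_\Omega|\Theta(\nabla b)|^2-\int_\Omega\varrho|\nabla a|^2.\tag{4}$$

**A dual Dirichlet problem.** By (1), $v^2\nabla\zeta=-\nabla^\perp P$. Hence $\operatorname{div}(v^{-2}\nabla P)=0$ in $\Omega$. Exhaust $\Omega$ by smooth domains $\Omega_n\Subset\Omega$, and solve
$$\operatorname{div}(\varrho\nabla\tilde a)=0\ \text{ in }\Omega_n,\qquad\tilde a=a\ \text{ outside }\Omega_n.$$
Then $\operatorname{div}(v^{-2}\nabla(P\tilde a))=0$ in $\Omega_n$, so the field
$$\beta_n=-\nabla(\zeta a)-v^{-2}\nabla^\perp(P\tilde a)$$
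is curl-free there. Also $\Theta(\beta_n)=v^{-1}\nabla^\perp\big(P(a-\tilde a)\big)$. Using first the equation for $P$ and then the equation for $\tilde a$,
$$\int_{\Omega_n}|\Theta(\beta_n)|^2=\int_{\Omega_n}\varrho|\nabla(a-\tilde a)|^2=\int_{\Omega_n}\varrho|\nabla a|^2-\int_{\Omega_n}\varrho|\nabla\tilde a|^2.$$

Between two consecutive marked ends of $\Omega$ lies an end on which $v$ has the opposite sign. So there are $m$ fixed discs outside $\Omega$ on which $\tilde a=a$ is constant, and the differences of consecutive constants include $\pm c_2,\dots,\pm c_m$. Let $D$ be a large disc containing them. We have $\varrho\ge c$ on $D\cap\Omega$, and $\nabla a=0$ on $D\setminus\Omega_n$ for large $n$. Poincaré's inequality on $D$ gives $\int_{\Omega_n}\varrho|\nabla\tilde a|^2\ge c|\mathbf c|^2$, uniformly in $n$.

A weak limit of the $\beta_n$ is therefore a curl-free field $\beta$ on $\Omega$, linear in $\mathbf c$, with
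$$\int_\Omega|\Theta(\beta)|^2\le\int_\Omega\varrho|\nabla a|^2-c|\mathbf c|^2.$$

**The functions $b$.** Restrict $\mathbf c$ to the subspace on which the $h$ periods of $\beta$ vanish. There $\beta=\nabla(b^0+b^1)$ with $v\nabla b^1\in L^2(\Omega)$. We can approximate $b^1$ by functions in $C_c^\infty(\Omega)$ in the seminorm $\|v\nabla\cdot\|_{L^2}$: truncate, multiply by $\chi_R\eta_\delta$, and mollify. Do this on a basis and apply (4). ∎

*Proof of Theorem A.* By Lemma 1 we may assume that $v$ has a finite number $F$ of nodal domains. Let $F_0$ of them contain marked ends, and let $F_1$ of them be bounded.

Let $\Omega$ be an unbounded nodal domain, and call a bounded component of $\mathbb R^2\setminus\Omega$ a *hole*. Since $v$ changes sign near each of its zeros, a boundary point of a hole lies in the closure of another nodal domain. That domain is contained in the hole.

Holes of distinct unbounded nodal domains are disjoint, because each such domain, together with its holes, lies in an unbounded component of the complement of the other. So there are at most $F_1$ holes in total.

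The spaces given by Lemma 2 for different domains are $\mathcal Q$-orthogonal. Their dimensions add up to at least $(2k-2)-F_0-F_1$. Since $F\ge F_0+F_1$, Lemma 1 gives $\operatorname{ind}(u)\ge2k-3$. ∎

## 3. The saddle solution

From now on $W=\frac12(1-u^2)^2$, $H=\tanh$, $\sigma=\int H'^2=\frac43$ and $\mu=\sqrt3$. The operator $\mathcal L=-\partial_t^2+W''(H(t))$ has spectrum $\{0,3\}\cup[4,\infty)$. Its eigenfunctions are $H'$ and the internal mode $Y=\operatorname{sech}t\tanh t$.

We use two published facts.

- There is a unique solution $S(s,t)$ with values in $[-1,1]$ and the sign of $st$ [DFP]. It is odd in each variable, and $S(s,t)=S(t,s)$.
- Its linearized operator has exactly one negative eigenvalue, and the eigenfunction has the symmetries of the square [Sc].

Put
$$K=S-H(s)H(t),\qquad m=\operatorname{sech}s\operatorname{sech}t,\qquad q=\operatorname{sech}^2s+\operatorname{sech}^2t.$$
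Let $\overline S=H(s)H(t)$ and $\underline S=\overline S/(1+m/2)$. Differentiation gives
$$\Delta\overline S-W'(\overline S)=-2m^2\overline S,\qquad\Delta\underline S-W'(\underline S)=\frac{m(1-m)\overline S}{(1+m/2)^3}.$$
These are ordered super- and subsolutions in the first quadrant. By uniqueness,
$$\underline S\le S\le\overline S\qquad(s,t\ge0).\tag{5}$$

**Lemma 3.** $K$ and its derivatives are $O(e^{-\mu\max(|s|,|t|)})$. There is $\kappa>0$ such that, as $s\to+\infty$,
$$K(s,\cdot)=-\kappa e^{-\mu s}Y+O(e^{-1.9s})\quad\text{in }L^2(\mathbb R),$$
and this expansion can be differentiated in $s$.

*Proof.* By (5), $|K|\le m/2$. Hence $(-\partial_s^2+\mathcal L)K=O(e^{-2s})$ in $L^2_t$. Now $K$ is odd in $t$, and $\mathcal L\ge4$ on odd functions orthogonal to $Y$. This gives the expansion for some real $\kappa$. Elliptic estimates and symmetry give the bounds on derivatives.

By (5), $g(s)=\int_0^\infty(H(t)-S)Y\,dt$ is positive and tends to zero. It satisfies $g''=(3+O(e^{-s}))g$. So $e^{\mu s}g$ has a positive limit, which means $\kappa>0$. ∎

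Kowalczyk and Liu [KL] showed that $S$ has no decaying Jacobi fields. We need to classify the bounded ones.

**Lemma 4.** Every bounded Jacobi field of $S$ is a linear combination of $S_s$ and $S_t$.

*Proof.* By Lemma 1, a nonzero bounded Jacobi field has at most two nodal domains. If it is odd in $t$, it therefore has no zero in $\{t>0\}$. So the fields odd in $t$ form a one-dimensional space, spanned by $S_s$. Likewise those odd in $s$ are multiples of $S_t$. A nonzero field that is even in both variables and odd under $s\leftrightarrow t$ would have at least four nodal domains.

It remains to exclude fields with all the symmetries of the square. Let $\rho=\sqrt{s^2+t^2}$ and $R=\sqrt5$. The Bessel function $J_0(\sqrt2\rho)$ has exactly one zero $\rho_0$ in $(0,R)$. We claim that every symmetric $\psi\in C_c^\infty$ with mean zero on $\{\rho=\rho_0\}$ satisfies
$$Q(\psi)\ge6\int_{\rho<R}S^2\psi^2.\tag{6}$$

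*Inside the disc.* Only the angular modes $l=0,4,8,\dots$ occur. Take $g_0=J_0(\sqrt2\rho)$ and $g_l=\rho^le^{-\rho^2/8}$ for $l\ge4$. In the corresponding modes, $g_0$ is a solution and $g_l$ is a positive supersolution for $-\Delta-2$ on the disc. Moreover,
$$Rg_0'(R)/g_0(R)=2.81\ldots,\qquad Rg_l'(R)/g_l(R)=l-\tfrac54\ge2.75.$$
Substitute $\psi_l=g_lf_l$ in each mode, which is allowed for $l=0$ by the mean condition. This gives
$$\int_{\rho<R}|\nabla\psi|^2-2\psi^2\ge\frac{2.75}{R}\int_{\rho=R}\psi^2.$$

*Outside the disc.* Let $\Phi=q(1-m)-3m^2$. We have $\overline S^2=1-q+m^2$, and (5) gives $S^2\ge(1-m)\overline S^2$. Hence $W''(S)\ge4-6q-6m\overline S^2$. From $(\operatorname{sech}^j)''=j^2\operatorname{sech}^j-j(j+1)\operatorname{sech}^{j+2}$ we compute
$$(-\Delta+4-6q)\Phi=6mq\overline S^2+m^3(20-6q)\ge6m\overline S^2\Phi.$$
So $L\Phi\ge0$ wherever $\Phi>0$.

Write $\Phi=q(1-m-3n)$, where $n=m^2/q=1/(1+\tau)$ and $\tau=\cosh(s+t)\cosh(s-t)$. Since $\cosh a\cosh b\ge\cosh\sqrt{a^2+b^2}$, on $\{\rho\ge R\}$ we have
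$$m\le0.212,\qquad\tau\ge11.8,\qquad1-m-3n\ge0.553.$$
The inequality $a\tanh a\le\log(2\cosh a)$ gives
$$-\rho\,\partial_\rho m\le m\log(4/m)\le0.623,\qquad-\rho\,\partial_\rho n\le\frac{\tau\log(4\tau)}{(1+\tau)^2}\le0.278.$$
As $q$ decreases along rays, $\rho\,\partial_\rho\log\Phi\le(0.623+0.834)/0.553<2.7$. Substituting $\psi=\Phi f$ gives
$$\int_{\rho>R}|\nabla\psi|^2+W''(S)\psi^2\ge-\frac{2.7}{R}\int_{\rho=R}\psi^2.$$
Adding the two inequalities proves (6).

Suppose $\psi_1\neq0$ is a bounded symmetric Jacobi field, and let $\psi_0$ be the negative eigenfunction. Some nontrivial combination $\psi$ of them satisfies the mean condition, and logarithmic cutoffs give $\limsup Q(\chi\psi)\le0$. By (6), $\psi=0$ on the disc. Applying $L$ and using unique continuation gives a contradiction. ∎

## 4. The energy of a ladder

We use a variational Lyapunov–Schmidt reduction. Constants are independent of $\alpha$ and of the parameter $p$ below, and $o(1)$ refers to $\alpha\to0$. Fix $\nu=1.7<\mu$.

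### The ansatz

Define $A(y)$ by $e^{-2A}=\alpha\operatorname{sech}(2\alpha y)/\sqrt{12}$. Then
$$A'=\alpha\tanh(2\alpha y),\qquad\sigma A''=32e^{-4A}.\tag{7}$$

The function $G=-\operatorname{sech}^\mu$ is strictly convex on $[-\frac12,\frac12]$. Put
$$C_0=2\mu\kappa^2\|Y\|_{L^2}^2\,12^{-\mu/2},\qquad\beta_*=C_0G'(\tfrac12)/\sigma.$$
Define $p_j^*\in(-\frac12,\frac12)$ by $C_0G'(p_j^*)=\sigma\beta_j$. The parameter $p=(p_1,\dots,p_N)$ ranges over a product $\mathcal P$ of disjoint compact subintervals of $(-\frac12,\frac12)$ centred at the $p_j^*$.

There are $k$ curves, each a graph $n_i=f_i(\tau_i)$.

- For the rails $i=\pm$, $(\tau_i,n_i)=(y,x)$. The base curves are $f^0_\pm=\pm A$, and we put $s_\pm=\alpha$.
- For the rungs $j=1,\dots,N$, $(\tau_j,n_j)=(x,y)$. The base curves are $f_j^0=y_j+s_j\lambda(x)$. Here $y_j=p_j/(2\alpha)$, $s_j=\tan\theta_j$, and $\lambda$ is a fixed smooth function equal to $|x|$ for $|x|\ge1$.

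Two rails, or two rungs, are called *parallel*. Put $\gamma_i=(1+s_i^2)^{-1/2}$, $d_i=\gamma_i(n_i-f_i(\tau_i))$, and
$$U_f=\prod_iH(d_i)+\sum_{i=\pm}\sum_{j=1}^NK(d_i,d_j)\prod_{l\ne i,j}H(d_l).$$
We seek $u=U_f+\phi$ with $f=f^0+h$, and write $\xi=(h,\phi)$.

Let $w=\max(1,\alpha|z|)$. A *weight* is a function $\omega$ with $1/w\le\omega\le w$ and $|\nabla\omega|\le\alpha\omega$. Functions on the plane multiply $h_i'$ through their restriction to the $i$-th base curve. Let $\mathcal H_\omega$ be the space with norm
$$\|\xi\|_\omega^2=\sum_i\Big(\alpha h_i(0)^2+\int\omega^2h_i'^2\Big)+\int\omega^2(\phi^2+|\nabla\phi|^2).$$
By Cauchy–Schwarz,
$$|h_i|\le C\alpha^{-1/2}\min\big\{\|\xi\|_w,\ w^{1/2}\|\xi\|_1,\ w^{3/2}\|\xi\|_{1/w}\big\}.\tag{8}$$

We work in the ball $\|\xi\|_w\le\alpha^{1/2}$. There $h$ is bounded and has limits at $\pm\infty$. The gap $D=f_+-f_-$ satisfies $e^{-D}\le C\alpha e^{-2\alpha|y|}$. With $e(u)=\frac12|\nabla u|^2+W(u)$, define
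$$J(u)=\lim_{R\to\infty}\Big(\int_{|z|<R}e(u)-2k\sigma R\Big),\qquad F_p(\xi)=J(U_f+\phi).$$
The expansion below shows that the limit exists and is a smooth function of $(p,\xi)$.

### Expansion of the energy

For a set $I$ of indices, let $U_I$ be the ansatz built from those curves alone, with $U_\emptyset=1$. Put
$$e_I=\sum_{I'\subset I}(-1)^{|I\setminus I'|}e(U_{I'}),\qquad\text{so that}\qquad e(U_f)=\sum_Ie_I.$$
Each $e_I$ is a polynomial of degree at most two in the slopes $f_i'$. Its coefficients are polynomials in $H$, $K$ and their derivatives.

For $i\in I$, these coefficients vanish when the quantities involving $d_i$ are replaced by their limits as $d_i\to\pm\infty$. No quantity involves two parallel indices. By Lemma 3, the coefficients and their derivatives are therefore
$$O\big(e^{-\mu\max_{i\in I}|d_i|}\big),\quad\text{and also}\quad O\big(e^{-\mu(|d_i|+|d_l|)}\big)\ \text{ for parallel }i\neq l\text{ in }I.\tag{9}$$
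Thus $F_p$ is a sum of six kinds of terms. Below, "const" does not depend on $p$ or $\xi$.

**(i) Single curves.** Here $e_{\{i\}}=H'(d_i)^2\big(1+\frac12\gamma_i^2(f_i'^2-s_i^2)\big)$. Suppose $f_i=a^\pm\tau+c^\pm+o(1)$ as $\tau\to\pm\infty$. The curve leaves the disc of radius $R$ at $\tau=\pm\gamma_iR-\gamma_i^2a^\pm c^\pm+o(1)$. So its renormalized energy is
$$\sigma\gamma_i\Big(\tfrac12\int(f_i'^2-s_i^2)-a^+c^++a^-c^-\Big).$$
The sum over $i$ is
$$\text{const}-\sigma\alpha^\mu\sum_j\beta_jp_j+\sum_i\sigma\gamma_i\int\big(\tfrac12h_i'^2-(f_i^0)''h_i\big).$$
Since $\sum\beta_j=0$, the sum is unchanged when all curves are translated together. The remaining terms are convergent integrals over the plane, so **$J$ is translation invariant**.

**(ii) Crossings**, $I=\{i,j\}$ with $i$ a rail and $j$ a rung. Here
$$e_I=m_0+m_1f_i'^2+m_2f_j'^2-\gamma_i\gamma_jS_sS_t\,(f_i'+f_j'),$$
with coefficients evaluated at $(d_i,d_j)$. The map $(d_i,d_j)$ has degree one and Jacobian $\gamma_i\gamma_j(1-f_i'f_j')$. So $\int m_0(1-f_i'f_j')$ is constant.

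Since $S_sS_t$ is odd in $s$, it equals $\partial_sM$ with $M$ exponentially decaying. Integrating $f_i'(y)\,\partial_x[M(d_i,d_j)]$ gives $\gamma_i\int S_sS_tf_i'=\gamma_j\int M_tf_i'f_j'$. The term with $f_j'$ is treated in the same way. Hence
$$\int e_I=\text{const}+\sum_{a,b\in I}\int m_{ab}(d_i,d_j)f_a'f_b',$$
with exponentially decaying $m_{ab}$.

**(iii) The two rails.** Write $H_\pm=H(d_\pm)$. For vertical straight rails,
$$e_I=H_+'H_-'\Big(1+H_+H_--\tfrac32(H_+'+H_-')+\tfrac12H_+'H_-'\Big).$$
Its integral in $x$ over either side of the midpoint is
$$4e^{-2D}\int_{-1}^1(1-H)\big(1-\tfrac32(1-H)\big)dH+O(e^{-3D})=-8e^{-2D}+O(e^{-3D}).$$
The same computation applies to derivatives in $D$. By (9), for general rails,
$$\int e_I=\int\Big(-16e^{-2D}+V_0(D)+\sum_{a,b=\pm}V_{ab}(D)f_a'f_b'\Big)dy.$$
Here $V_0=O(\alpha e^{-\nu D})$ and $V_{ab}=O(e^{-\nu D})$, together with their derivatives. At $\xi=0$ this term does not depend on $p$.

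**(iv) Two rails and one rung.** By (9) the coefficients are $O(\alpha^\nu e^{-c(|d_+|+|d_-|+|d_j|)})$. So at $\xi=0$ this term equals $\mathcal E(A(y_j))+O(\alpha^2)$, where $\mathcal E(A)$ is its value for the straight lines $x=\pm A$, $y=0$. We claim that
$$\mathcal E(A)=-2\mu\kappa^2\|Y\|_{L^2}^2\,e^{-2\mu A}(1+o(1))\qquad(A\to\infty).\tag{10}$$

By symmetry it suffices to integrate over $x>0$. Replacing $H(x+A)$ by $1$ there costs $O(e^{-(2+\nu)A})$. Write $S=S(x-A,y)$ and $K_-=K(x+A,y)$. The integrand becomes
$$\big[e(S+K_-H(x-A))-e(S)\big]-\big[e(H(y)+K_-)-e(H(y))\big].$$
The terms of degree at least two in $K_-$ cancel up to a factor $O(e^{-\mu|x-A|})$, and contribute $O(e^{-3\nu A})$. Since $S$ and $H(y)$ are solutions, the linear terms reduce to the boundary integral
$$H(A)\int S_s(A,y)K(A,y)\,dy.$$
By Lemma 3 this is $-\mu\kappa^2\|Y\|_{L^2}^2e^{-2\mu A}(1+o(1))$. Since $2+\nu>2\mu$, (10) follows.

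**(v) Sets containing two rungs.** Two rungs are at least $c/\alpha+c\alpha^{1+\mu}|x|$ apart. These terms and their derivatives are smaller than every power of $\alpha$, even with polynomial weights. We omit all such terms below.

**(vi) Terms containing $\phi$.** These are
$$\langle E,\phi\rangle+\int\tfrac12|\nabla\phi|^2+\tfrac12W''(U_f)\phi^2+2U_f\phi^3+\tfrac12\phi^4,$$
where $E=-\Delta U_f+W'(U_f)$.

Regard $U$ as a function of $d=(d_i)$, with partial derivatives $U_i$ and $U_{il}$. Put $Z_i^f=-\gamma_iU_i$ and $g_{il}=\nabla d_i\cdot\nabla d_l$. Let $g^0_{il}=1$ for equal or parallel indices, and $g^0_{il}=0$ otherwise. Then
$$E=-\sum_iZ_i^ff_i''-\sum_{i,l}U_{il}(g_{il}-g_{il}^0)+\mathcal R(d),\qquad\mathcal R=W'(U)-\sum_{i,l} U_{il}g_{il}^0.$$
Here $g_{ii}-1=\gamma_i^2(f_i'^2-s_i^2)$, and $g_{ij}=-\gamma_i\gamma_j(f_i'+f_j')$ for a rail and a rung. The term with $h_i''$ is integrated by parts once.

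The $U_{il}$ obey (9) with $I=\{i,l\}$. The remainder $\mathcal R$ vanishes for configurations with no parallel pair. Inclusion–exclusion in each orthant of $d$ therefore bounds $\mathcal R$ and its derivatives by $C\sum e^{-\mu(|d_i|+|d_l|)}$, summed over parallel pairs.

Setting $\xi=0$ in (i)–(vi) gives, uniformly on $\mathcal P$,
$$F_p(0)=\text{const}+C_0\alpha^\mu\sum_j\big(G(p_j)-G'(p_j^*)p_j\big)+o(\alpha^\mu).\tag{11}$$

### Derivatives of the energy

Write $Z_i=Z_i^{f^0}$ and
$$Zg=\sum_i Z_i\,g_i(\tau_i),\qquad Z_i^*\phi=\int Z_i\phi\,dn_i,\qquad(\Gamma\xi)_i=h_i''+Z_i^*\phi.$$
The representation $u=U_f+\phi$ is redundant. We remove the redundancy by imposing $\Gamma\xi=0$.

Define the quadratic forms
$$T(\xi)=64\int e^{-4A}(h_+-h_-)^2dy,$$
$$B(\xi)=\sigma\|h'\|_{L^2}^2+2\|Z^*\phi\|_{L^2}^2+\int\big(|\nabla\phi|^2+W''(U_{f^0})\phi^2\big)+B_\times(\xi).$$
Here $B_\times$ collects the terms $h_a'h_b'$ of $F_p''(0)$ coming from (ii), and the terms $h_a'\phi$ coming from the rail–rung products $U_{ij}g_{ij}$ in (vi). Its coefficients decay exponentially away from the $2N$ crossings.

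**Lemma 5.**

(a) $|F_p'(0)\eta|\le C\alpha\|\eta\|_{1/w}$.

(b) For $\omega\in\{1,w\}$,
$$|(F_p''(\xi)-F_p''(0))[\xi',\eta]|\le C\alpha^{-1/2}\|\xi\|_w\|\xi'\|_\omega\|\eta\|_{1/\omega}.$$

(c) $F_p''(0)$ is bounded on $\mathcal H_\omega\times\mathcal H_{1/\omega}$, uniformly in $\alpha$ and in the weight. On $\ker\Gamma$ it equals $B-T+o(1)$ in this norm.

*Proof.* A derivative falls either on a factor $f'$, $\phi$ or $\nabla\phi$, or on a coefficient. In the second case it produces an undifferentiated $h$, which costs $\alpha^{-1/2}$ by (8). Products of three or four factors are controlled by the Sobolev inequality and by $\sup_\tau\int\phi^2dn\le C\|\phi\|_{H^1}^2$.

The $j$-th derivatives of (iv) and of the $V$-terms in (iii) are $O(\alpha^{\nu-j/2})$. Those of $\int e^{-2D}$ are $O(\alpha^{1-j/2})$. These bounds hold with all arguments measured in $\|\cdot\|_{1/w}$.

Every term in (ii) and (vi) contains at least two *small factors*, meaning factors of size $O(\alpha+\|\xi\|_w)$ in $L^2$ with weight $w$. They are:

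- $h'$, $\phi$ and $\nabla\phi$;
- $(f_i^0)''$ and $((f_i^0)')^2-s_i^2$;
- $(f_i^0)'$ localized at a crossing;
- the rail–rail coefficients in $E$, whose norm is $O(\alpha^{\nu-1/2})$.

If $j\ge1$ of three derivatives fall on coefficients, at least $j-1$ small factors remain. The total cost is at most $C\alpha^{-j/2}\alpha^{(j-1)/2}=C\alpha^{-1/2}$. The weighted factors absorb the powers of $w$ in (8). This proves (b).

At $\xi=0$ the small factors are $O(\alpha)$, even with higher powers of $w$. By (7), the linear rail terms in (i) cancel the derivative of $-16\int e^{-2D}$ up to a relative error $O(\alpha^2)$. The linear rung terms are $O(\alpha^{\mu+1/2})$. This proves (a).

In $F_p''(0)$, all terms with an undifferentiated $h$ other than $-T$ are $O(\alpha^{1/2})$. On $\ker\Gamma$ we have $-2\langle Zh'',\phi\rangle=2\|Z^*\phi\|^2$. What remains is $B+o(1)$. This proves (c). ∎

## 5. The Hessian

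Call $(g,-Zg)$, with $g\in H^1(\mathbb R)^k$, a *gauge vector*. We have $\Gamma(g,-Zg)=-\mathcal Gg$, where $\mathcal G=-\partial^2+Z^*Z$.

Away from the crossings, $Zg$ is close to $\pm H'(d_i)g_i$ along the $i$-th curve, and $g'$ controls $g$ across a crossing. Hence $\|g'\|^2+\|Zg\|^2\ge c\|g\|^2_{H^1}$. So $\mathcal G:H^1\to H^{-1}$ is uniformly invertible. The same holds with any weight, since conjugation by $\omega$ changes $\mathcal G$ by $O(\alpha)$.

Let $\Lambda$ denote the following $N+2$ functionals:
$$\Lambda_j=h_j(0),\qquad\Lambda_x=h_+(0)+h_-(0),\qquad\Lambda_y=\int(h_+-h_-)\tanh(2\alpha y)\operatorname{sech}^2(2\alpha y)\,dy.$$
Put $X_\omega=\mathcal H_\omega\cap\ker\Gamma\cap\ker\Lambda$.

We define a projection $\Pi_p$ onto $X_\omega$ in two steps. First add the gauge vector that achieves $\Gamma=0$. Then achieve $\Lambda=0$ by adding constants to the $h_j$, a common constant to $h_\pm$, and a multiple of the gauge-corrected vector $h_\pm=\pm\alpha\tanh(2\alpha y)$. This last vector has norm $O(\alpha^{3/2})$ and $\Lambda_y=\frac23+o(1)$. By (8), $\Pi_p$ is uniformly bounded for every weight. It depends smoothly on $p$.

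Let $r=A(0)^{1/2}$, so that $1\ll r\ll A(0)$. Write $h'_{\rm out}$ for the restriction of $h'$ to points at distance more than $r$ from all crossings.

**Lemma 6.** There are uniformly bounded functionals $\ell_1,\dots,\ell_{2N}$, depending only on $(h',\phi)$ within distance $r$ of the crossings, such that
$$B(\xi)\ge\tfrac\sigma2\|h'_{\rm out}\|^2+c\big(\|h'\|^2+\|\phi\|_{H^1}^2\big)-C\sum_a\ell_a(\xi)^2-C\|\Gamma\xi\|_{L^2}^2.$$

*Proof.* The spectral gap of $\mathcal L$ gives, for functions of one variable,
$$\int\big(\phi_n^2+W''(H)\phi^2\big)dn+2\Big(\int H'\phi\,dn\Big)^2\ge c\|\phi\|_{H^1(\mathbb R)}^2.\tag{12}$$

*One crossing.* Carry out our constructions for one straight rail and one straight rung, so that $U=S$. By (i), (ii) and (vi), the Hessian is a bounded form $B_S$ in $(h',\phi)\in(L^2)^2\times H^1$. Since $S$ is a solution, $B_S=Q(Zh+\phi)$ for smooth compactly supported $h$ and $\phi$, and such pairs are dense. So $B_S$ has index one, and gauge vectors lie in its radical.

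Conversely, let $(h',\phi)$ lie in the radical. Then $\psi=Zh+\phi$ is a Jacobi field with $|\psi|\le C(1+|z|)^{1/2}$. Along each end, $\int\psi H'(n)\,dn$ grows sublinearly and has an exponentially decaying second derivative, so it is bounded. Hence $h$ and $\psi$ are bounded. Lemma 4 gives $\psi=Z\mathbf c$ with $\mathbf c$ constant. Then $\phi=-Z(h-\mathbf c)$, which forces $h-\mathbf c\in H^1$. So the radical consists of gauge vectors, and on $\ker\Gamma$ the form $B_S$ is nondegenerate with index one.

On $\ker\Gamma$, $B_S$ is given by the formula for $B$. Along a weakly null sequence in $\ker\Gamma$, both $\phi$ and $h'$ tend to zero in $L^2_{\rm loc}$, because $h''=-Z^*\phi$. So the terms localized at the crossing tend to zero. With (12), this shows that $B_S$ is a compact perturbation of a coercive form. Therefore $B_S+C\ell^2$ is coercive on $\ker\Gamma$ for one bounded functional $\ell$.

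*Localization.* Choose a partition $\sum\chi^2=1$ with $|\nabla\chi|\le C/r$, consisting of three kinds of pieces:

- one within distance $r$ of each crossing;
- pieces along single curves, at distance at least $cr$ from the other curves;
- one at distance at least $cr$ from all curves.

Multiply $(h',\phi)$ by these functions. Then $B(\xi)=\sum B(\chi\xi)$ and $\Gamma(\chi\xi)=\chi\Gamma\xi$, up to errors of relative size $O(1/r)$ in the norm $\|h'\|+\|\phi\|_{H^1}$.

On a piece of the first kind, $B$ and $\Gamma$ converge to those of the model, after a possible change of sign of $\phi$. Project $\chi\xi$ onto the model $\ker\Gamma$ and use the coercivity of $B_S+C\ell^2$. On a piece of the second kind, keep the term $\sigma\|\chi h'\|^2$ and use (12). On the last piece, $W''(U_{f^0})\ge3$. Summing proves the lemma. ∎

**Proposition 7.** On $X_1$, the form $F_p''(0)$ has index $2N+1$ and no spectrum in $(-c,c)$. If a functional satisfies $|\ell(\eta)|\le\|\eta\|_{1/w}$, then the solution $\xi\in X_1$ of $F_p''(0)[\xi,\cdot]=\ell$ on $X_1$ satisfies $\|\xi\|_w\le C$.

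*Proof.* *Positive directions.* Put $g=h_+-h_-$. Impose the $2N+1$ conditions $\ell_a=0$ and $\int g\operatorname{sech}^2(2\alpha y)\,dy=0$. The Legendre problem $-g''=\lambda\operatorname{sech}^2\!\cdot g$ has eigenvalues $0,2,6,\dots$, with first eigenfunctions $1$ and $\tanh$. Since also $\Lambda_y=0$,
$$T(\xi)=\tfrac{16}3\alpha^2\int g^2\operatorname{sech}^2(2\alpha y)\le\tfrac29\|g'\|^2\le\tfrac\sigma3\|h'\|^2,\qquad\alpha g(0)^2\le C\|h'\|^2.$$
Deleting $h'$ near the crossings changes $h$ by $O(\sqrt r)\|h'\|$, and $\sqrt r=o(\alpha^{-1/2})$. So in fact $T\le\frac\sigma3\|h'_{\rm out}\|^2+o(1)\|h'\|^2$. Lemmas 5(c) and 6 give $F_p''(0)\ge c\|\cdot\|_1^2$ on this subspace.

*Negative directions.* At each crossing, cut off the negative eigenvector of $B_S$, take $h(0)=0$, and apply $\Pi_p$. The projection changes the vector by $o(1)$, and $T=o(1)$ on it. Add the vector $h_\pm=\pm\alpha^{-1/2}$, $h_j=0$, $\phi=0$. It lies in $X_1$ and in the radical of $B$, and has $T=64/3$. On the span of these $2N+1$ vectors, $F_p''(0)\le-c\|\cdot\|_1^2$. The min–max principle gives the first assertion, and hence $\|\xi\|_1\le C$.

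*The weighted bound.* We use Agmon's argument. Let $\omega=\min(w,M)$. Let $\omega^2\xi$ be obtained by multiplying $(h',\phi)$ by $\omega^2$ and keeping $h(0)$. Test the equation with $\Pi_p(\omega^2\xi)$.

The gauge correction in $\Pi_p$ is $O(\alpha)\|\xi\|_\omega$ in $\mathcal H_{1/\omega}$. The finite-rank correction, $T$ and $\ell$ each contribute $O(\|\xi\|_\omega)$, because $\|\xi\|_1\le C$. Commuting one factor $\omega$ through $B$ gives
$$B(\omega\xi)\le C\|\xi\|_\omega+o(1)\|\xi\|_\omega^2.$$
We have $\omega=1$ near the crossings and $\|\Gamma(\omega\xi)\|_{L^2}\le C\alpha\|\xi\|_\omega$. So Lemma 6 gives $B(\omega\xi)\ge c\|\xi\|_\omega^2-C$. Hence $\|\xi\|_\omega\le C$, and we let $M\to\infty$. ∎

## 6. Proof of Theorem B

**Reduction to $p$.** By Lemma 5 and Proposition 7, the equation $F_p'(\xi)|_{X_1}=0$ is a fixed point problem on a ball of radius $C\alpha$ in $X_w$, with contraction constant $O(\alpha^{1/2})$. Its solution $\xi(p)$ is smooth in $p$, by the implicit function theorem and the smoothness of $\Pi_p$. It satisfies
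$$\|\xi(p)\|_w\le C\alpha,\qquad\Psi(p):=F_p(\xi(p))=F_p(0)+O(\alpha^2).$$
By Lemma 5(b) with $\omega=1$, the form $F_p''(\xi(p))$ has index $2N+1$ on $X_w$.

Since $\mu<2$, the expansion (11) also holds for $\Psi$. By the strict convexity of $G$, $\Psi$ attains its minimum at an interior point $\bar p$ of $\mathcal P$. Let $(f,\phi)$ be the corresponding pair, and put $u=U_f+\phi$.

Let $\mathcal A=(f^0,0)+\mathcal H_w$. This affine space does not depend on $p$. The pairs $(f^0(p),0)+\xi$, with $\xi$ in the space $X_w$ belonging to $p$, form a submanifold $\mathcal M$ of $\mathcal A$. The point $(f,\phi)$ is critical for $J|_{\mathcal M}$. The Hessian there is the direct sum of $D^2\Psi(\bar p)\ge0$ and $F_{\bar p}''(\xi(\bar p))|_{X_w}$. So it has index $2N+1$.

**Regularity.** Since $\Gamma\xi=0$, we have $\|wh''\|_{L^2}\le C\alpha$. For $\psi\in C_c^\infty$, the vector $(0,\psi)-\Pi_{\bar p}(0,\psi)$ has norm at most $C\|\psi/w\|_{L^2}$ in $\mathcal H_{1/w}$. Hence $w(-\Delta u+W'(u))\in L^2$, and $\phi$ lies in $H^2$ with weight $w$. The translates of $(f,\phi)$ therefore form a differentiable family in $\mathcal A$. Its tangent vectors $(\dot f_\pm,\dot f_j,\dot\phi)$ are
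$$t_x=(-1,\ f_j',\ \phi_x),\qquad t_y=(f_\pm',\ -1,\ \phi_y).$$

**The remaining directions.** We claim that
$$\mathcal H_w=T_{(f,\phi)}\mathcal M+\{(g,-Z^fg):g\in H^1_w\}+\operatorname{span}(t_x,t_y).\tag{13}$$

On the second summand $\Gamma=-\mathcal G+O(\alpha^{1/2})$, which is invertible. So every vector can be corrected into $\ker\Gamma$ by an element of that summand. It suffices to find $N+2$ vectors in the right side of (13) whose corrections have linearly independent images under $\Lambda$.

Let $t_j\in T\mathcal M$ be the derivative in $y_j$ of $(f^0(p),0)+\Pi_p\xi(\bar p)$. Differentiating the identities $\Lambda\Pi_p=0$ and $\Gamma\Pi_p=0$ shows that $\Lambda t_j$ is the $j$-th unit vector and that $\Gamma t_j=O(\alpha)$. Also $\Gamma t_x$ and $\Gamma t_y$ are $O(\alpha)$ in $H^{-1}_w$. So all these corrections have $\|g\|_{H^1}=O(\alpha)$, and they change $\Lambda$ by $O(\alpha^{1/2})$.

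Up to $o(1)$, the values of $(\Lambda_1,\dots,\Lambda_N;\Lambda_x;\Lambda_y)$ on the corrected $t_j$, $t_x$, $t_y$ are
$$(\delta_{1j},\dots,\delta_{Nj};0;0),\qquad(0,\dots,0;-2;0),\qquad(-1,\dots,-1;0;\tfrac23).$$
These are linearly independent, which proves (13).

**Conclusion.** The derivative $J'$ vanishes on the first summand of (13) by construction. It vanishes on the second because those variations do not change $u$ to first order. It vanishes on the third by translation invariance. So $(f,\phi)$ is critical in $\mathcal A$. Testing with $(0,\psi)$ gives $\Delta u=W'(u)$. As $u$ is bounded and nonconstant, $|u|<1$.

The last two summands of (13) lie in the radical of $J''$. For the second, differentiate the identity $J'(g,-Z^fg)=0$, which holds at all nearby points of $\mathcal A$. For the third, note that translates of a critical point are critical. So $J''$ has index $2N+1$ on $\mathcal H_w$. Since $J''[(0,\psi),(0,\psi)]=Q(\psi)$,
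$$\operatorname{ind}(u)\le2N+1=2k-3.$$

By [Wa, WW], $u$ is a multiple-end solution. Since $\phi\to0$ at infinity and $h$ is bounded, its ends have exactly the $2k$ prescribed directions. Theorem A now gives $\operatorname{ind}(u)=2k-3$. ∎
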